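\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\def\d{\delta}
\def\U{\mathbb U}
\def\Ld{{\mathcal L}_\d}
\def\Ll{{\mathcal L}_{\d,\ell}}
\def\DCF{\operatorname{DCF}}
\def\SDCFe{\operatorname{SDCF}_{p,\epsilon}}
\def\tp{\operatorname{tp}}
\def\acl{\operatorname{acl}}
\def\dcl{\operatorname{dcl}}
\def\td{\operatorname{trdeg}}
\def\RM{\operatorname{RM}}
\def\sep{\mathrm{sep}}

\title[Finite Morley rank in separably differentially closed fields]{Sets of finite Morley rank in separably differentially closed fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

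\begin{abstract}
We describe the finite rank part of the theory of separably differentially closed fields of positive characteristic, and in particular of $\DCF_p$. Every strongly minimal set is a finite cover of a pure set. It is therefore $\aleph_0$-categorical, which fails in characteristic zero. A definable set either maps definably onto the field or has finite Morley rank, and in the second case its invariant subvarieties have bounded degree. We also show that every finite-dimensional differential equation has a first integral or a strongly minimal quotient, and that Morley rank is computable.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Strongly minimal sets are the basic objects in the model theory of differential equations. Hrushovski and Sokolovi\'c \cite{HSo} showed that a strongly minimal set in $\DCF_0$ is nonorthogonal to the constants, nonorthogonal to a Manin kernel, or geometrically trivial. The last class has resisted classification. A question usually attributed to Lascar asked whether its members are at least $\aleph_0$-categorical. Hrushovski \cite{Hr} proved this in order one, but Freitag and Scanlon \cite{FS} showed that the equation of the $j$-function is a counterexample. Morley rank also behaves badly in $\DCF_0$; for instance, it differs from Lascar rank \cite{HSc}.

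\medskip

In characteristic $p>0$, the theory $\DCF_p$ goes back to Wood \cite{Wo} and Shelah \cite{Sh}. Ino and Le\'on S\'anchez \cite{ILS} placed it in the family $\SDCFe$ of theories of separably differentially closed fields, as the case $\epsilon=0$. They proved that these theories are complete and stable, and that they eliminate quantifiers in a language $\Ll$ with differential $\lambda$-functions. The theories are not superstable, and it is not obvious that they have any infinite set of finite rank. Examples in $\DCF_p$ were found recently by Kowalski, Le\'on S\'anchez and Martin-Pizarro \cite{KLM}: the nonzero solutions of $\d x=x^{p^k+1}$, $k>0$, form a strongly minimal set with no structure at all.

\medskip

We show that, up to finite covers, every strongly minimal set behaves like these examples. Fix $p>0$, $\epsilon\in\mathbb N_0\cup\{\infty\}$, and a sufficiently saturated model $\U$ of $\SDCFe$.

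\begin{definition}
An interpretable set $Q$ is \emph{pure} if every definable subset of every $Q^r$ is a Boolean combination of conditions $x_i=x_j$ and $x_i=q$, with $q\in Q$.
\end{definition}

\noindent{\bf Theorem A.} {\it Every strongly minimal set $X\subseteq\U^m$ carries a definable equivalence relation with finite classes whose quotient is pure.}

\medskip

In particular $X$ is geometrically trivial and $\aleph_0$-categorical: if $X$ is defined over a model $K$, then the $r$-tuples of points of $X$ outside $K$ realise only finitely many types over $K$. So Lascar's question has a positive answer in characteristic $p$, in every order and for arbitrary parameters. For sets of higher rank we prove the following.

\medskip

\noindent{\bf Theorem B.} {\it For a definable set $X\subseteq \U^m$ the following are equivalent.
\begin{itemize}
\item[(i)] There is no definable map from $X$ onto $\U$.
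\item[(ii)] $X$ has ordinal Morley rank.
\item[(iii)] $X$ has finite Morley rank.
\item[(iv)] There is one formula $\varphi(x,y)$ such that every definable subset of $X$ is a Boolean combination of instances of $\varphi$.
\end{itemize}
Suppose these hold, and $X$ is defined over an $\Ll$-substructure $F$ that is finitely generated as a differential field. Then the structure induced on $X$ over $F$ is $\aleph_0$-categorical.}

\medskip

Behind (iv) is a bound on the degrees of all invariant subvarieties (Theorem~\ref{degree}). The next result shows that the sets of Theorem A arise in every equation that has no first integral.

\medskip

\noindent{\bf Theorem C.} {\it Let $K\prec\U$, and let $L\subseteq\U$ be a proper differential field extension of $K$ that is finitely generated as a field over $K$. Then either $L$ has a constant outside $L^pC_K$, or $L^{\sep}$ contains a generic point over $K$ of a $K$-definable strongly minimal set.}

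\medskip

\noindent{\bf Theorem D.} {\it Let $F$ be an $\Ll$-substructure of $\U$ that is finitely generated as a field. There is an algorithm which, given a formula over $F$, computes its Morley rank and, when this is finite, its Morley degree. In particular, strong minimality is decidable.}

\medskip

The proofs compare transcendence degree with $p$-rank over the constants. The latter is definable, and the two agree on sets of finite Morley rank (Section~\ref{secwide}). This is related to the degeneracy divisor of a foliation in characteristic $p$; see \cite{MP}. The main new step, in Section~\ref{secbound}, bounds the $p$-rank that the parameters of an invariant subvariety can contribute, independently of its degree. It rests on the Jordan--H\"older theorem for differential modules. Theorems B, A, C and D are then proved in Sections \ref{secfinite}, \ref{secsm}, \ref{secquot} and \ref{secalg}.

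\

\noindent{\bf Conventions.} Tuples are finite. A definable set is a subset of some $\U^m$, and parameters are allowed; we make no claim about arbitrary imaginary sets. A \emph{model} is a small elementary substructure of $\U$. We write $C$ for the constants of $\U$, $C_L$ for those of a differential field $L$, and $\Ld$ for the language of differential fields. When $\epsilon$ is finite, $\bar a$ is the differential $p$-basis named in $\Ll$.

\section{Preliminaries}

This section fixes notation and collects what we need from \cite{ILS} and \cite{Ko}.

\subsection{Differential algebraic preliminaries}
For $A\subseteq\U$ and a tuple $z$, define the \emph{$p$-rank} $\rho(z/A)$ by
$$[C(A,z):C(A)]=p^{\rho(z/A)}.$$
Since $\U^p\subseteq C$, this is the rank function of a pregeometry. In particular $\rho(zw/A)=\rho(z/A)+\rho(w/Az)$. For a tuple $c$, the condition $\rho(z/c)=d$ concerns the $C$-linear relations among finitely many monomials, and so it is first-order.

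Given differential fields $L\subseteq D$, a \emph{new constant} of $D$ over $L$ is an element of $C_D\setminus D^pC_L$.

\begin{lemma}\label{rho}
Let $L\subseteq D=L(z)$ be subfields of $\U$ with $D/L$ separable. Then $\rho(z/L)\le\td(z/L)$. If $L$ and $D$ are differential fields, equality holds if and only if $D$ has no new constants over $L$. Moreover, a constant of $D$ is new if and only if it is not in $LD^p$.
\end{lemma}
\begin{proof}
By separability $[D:LD^p]=p^{\td(z/L)}$, which gives the inequality. A differential subfield of $\U$ is linearly disjoint from $C$ over its own constants \cite[II.1]{Ko}. Applied to $D$, this gives $[CD:CL]=[D:LC_D]$. Applied to $L$, it gives $C_D\cap LD^p=D^pC_L$. The remaining assertions follow.
\end{proof}

Differential modules are always finite-dimensional. A module is \emph{trivial} if it has a basis of horizontal vectors (vectors killed by $\d$), and \emph{unipotent} if it is an iterated extension of trivial modules. Both classes are closed under subquotients, and a nonzero unipotent module has a nonzero horizontal vector.

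\subsection{Model-theoretic preliminaries}
We call a small $\Ll$-substructure of $\U$ a \emph{closed field}. Equivalently, it is a small differential subfield $L$ with $\U/L$ separable, which contains $\bar a$ when $\epsilon$ is finite. The following is contained in \cite[\S\S5--6]{ILS}. Part (3) combines the extension results there with quantifier elimination and saturation.

\begin{fact}\label{basic}
Let $L$ be a closed field.
\begin{enumerate}
\item A differential $L$-isomorphism between closed fields containing $L$ is elementary.
\item A small differential subfield of $\U$ containing $L$, with no new constants over $L$, is closed. In particular $L^{\sep}$ is closed.
\item Every small separable differential extension of $L$ embeds in $\U$ over $L$. When $\epsilon=\infty$, the image can be chosen closed.
\end{enumerate}
\end{fact}

A model $K$ is existentially closed in its purely transcendental differential extensions. So $\d:K\to K$ is onto, and every system $\d\Psi=A\Psi$ over $K$ has an invertible matrix solution in $K$. For $\epsilon=0$ the next lemma can be found in \cite{KLM}.

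\begin{lemma}\label{amalg}
Let $L$ be closed. If $D$ and $D'$ are closed fields containing $L^{\sep}$, then $D$ has a conjugate over $L^{\sep}$ that is linearly disjoint from $D'$ over $L^{\sep}$. Also $\dcl(L)=L$ and $\acl(L)=L^{\sep}$.
\end{lemma}
\begin{proof}
Both fields are regular over $L^{\sep}$. So the fraction field of $D\otimes_{L^{\sep}}D'$ is a differential field, separable over each factor. Embed it in $\U$ over $D'$, with closed image if $\epsilon=\infty$. The image of $D$ is closed; for finite $\epsilon$ this is because $\bar a$ is a differential $p$-basis of it. By Fact~\ref{basic}(1) it is a conjugate of $D$.

Consequently an element outside $L^{\sep}$ has infinitely many conjugates over $L$. Finally, the $L$-automorphisms of $L^{\sep}$ are differential, and hence elementary.
\end{proof}

By the lemma and Ramsey's theorem, every type over a model $K$ has a $K$-indiscernible sequence of realisations $(z_i)$ such that the fields $K(z_i)$ are linearly disjoint over $K$. We call such a sequence \emph{free}.

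\subsection{$D$-varieties}
For an $m$-tuple $s$ of polynomials in $m$ variables, put
$$s^\sharp=\{z\in\U^m:\d z=s(z)\}.$$
A \emph{$D$-variety} over a model $K$ is a geometrically integral variety $V\subseteq\mathbb A^m$ over $K$, together with such an $s$ over $K$, for which $I(V)$ is stable under the derivation of $K[x]$ that extends $\d$ by $x\mapsto s(x)$. We put $V^\sharp=V(\U)\cap s^\sharp$. A \emph{$D$-subvariety} is a subvariety, over a possibly larger model, that is a $D$-variety for the same $s$.

The Zariski locus over $K$ of a point of $s^\sharp$ is a $D$-variety. Conversely, by Fact~\ref{basic}(3), $V^\sharp$ contains a Zariski-generic point of $V$ over every model containing $K$. Every differential subfield of $\U$ that is finitely generated as a field over $K$ is generated by such a generic point. Removing a hypersurface $g=0$ from $V$ gives another $D$-variety, with $1/g$ as an extra coordinate. A \emph{first integral} of $V$ is a new constant of $K(V)$ over $K$.

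\begin{lemma}\label{generic}
Let $V$ be a $D$-variety over $K$, of dimension $n$, with no first integral. Let $K'\supseteq K$ be a model. The generic points $z$ of $(V^r)^\sharp$ over $K'$ realise a single type over $K'$, and satisfy $\rho(z/K')=rn$.
\end{lemma}
\begin{proof}
By Lemma~\ref{rho}, a first integral is a rational function $f$ on $V$ with $\d f=0$ and $df\ne0$. This is a first-order condition on the coefficients of $f$, so $V$ has no first integral over any model. Choose $z_1,\dots,z_r$ in turn, each generic over a model containing $K'$ and the earlier ones. Additivity gives $\rho(z/K')=rn$, so $V^r$ has no first integral over $K'$. Now apply Lemma~\ref{rho} and Fact~\ref{basic}.
\end{proof}

\section{Wide and narrow sets}\label{secwide}

In this section we prove the equivalence of (i), (ii) and (iii) in Theorem B.

\begin{definition}
A definable set is \emph{wide} if it admits a definable map onto $\U$, and \emph{narrow} otherwise.
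\end{definition}

\begin{lemma}\label{transc}
If a $K$-definable function $f:X\to\U$ takes a value that is differentially transcendental over the model $K$, then $X$ is wide.
\end{lemma}
\begin{proof}
A differentially transcendental element generates no new constants \cite[II.9]{Ko}. So all such elements have the same type over $K$. By compactness, $f(X)$ contains $\{u:g(u)\ne0\}$ for some nonzero differential polynomial $g$. Let $N$ exceed the order of $g$. By the axioms of $\SDCFe$ \cite[\S4]{ILS}, every equation $\d^Nu=b$ has a solution with $g(u)\ne0$. Hence $\d^N\circ f$ is onto.
\end{proof}

\begin{lemma}\label{unfold}
Let $X$ be definable over a closed field $F$. There is an injective $F$-definable map $h$ on $X$ with the following property. Let $x\in X$, let $K\supseteq F$ be a model, and let $\sigma:K\langle h(x)\rangle\to\U$ be a differential $K$-embedding, with closed image if $\epsilon=\infty$. Then $\sigma(x)\in X$ and $\sigma(h(x))=h(\sigma(x))$. If $X$ is quantifier-free $\Ld$-definable, we can take $h$ to be the identity.
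\end{lemma}
\begin{proof}
Define $X$ by a quantifier-free $\Ll(F)$-formula. Let $h$ list the variables and all the terms that occur in it, together with the following terms. For finite $\epsilon$, with each $\ell_i(\tau)$ include all the $\ell_j(\tau)$. For $\epsilon=\infty$, with each $\ell_{n,i}(\tau_1,\dots,\tau_n;\tau_{n+1})$ include all the $\ell_{k,j}(\tau_1,\dots,\tau_k;\tau_{k+1})$ with $k\le n$.

The map $\sigma$ preserves being a constant and being a nonconstant. It also preserves the equations that determine the listed $\lambda$-functions. When $\epsilon=\infty$, these equations witness every relevant $p$-dependence among constants, and $p$-independence is preserved because the image is closed. By induction, $\sigma$ commutes with each listed term, which proves the claim. The last sentence is clear.
\end{proof}

\begin{proposition}\label{tame}
Let $X$, $F$ and $h$ be as above, with $X$ narrow. For every $x\in X$ and every closed $L\supseteq F$, the field $D=L\langle h(x)\rangle$ is finitely generated as a field over $L$, and has no new constants over $L$.
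\end{proposition}
\begin{proof}
First let $L=K$ be a model. By Lemma~\ref{transc}, each entry of $h(x)$ is differentially algebraic over $K$. Since $D/K$ is separable, each entry is a zero of a differential polynomial whose separant does not vanish there \cite[\S3]{ILS}. So $D$ is finitely generated as a field.

Suppose $\gamma\in D$ is a new constant. Write $\gamma=f(x)$, where $f$ is a differential rational function of $h$ over $K$, extended by zero where it is undefined.

\smallskip
\noindent\underline{Finite $\epsilon$.} Let $D_1=D(u,u_1,u_2,\dots)$, where $u^p=\gamma$ and the $u_i$ are indeterminates. As $\d\gamma=0$, we can extend $\d$ by $\d u=u_1$ and $\d u_i=u_{i+1}$. The tuple $(\bar a,\gamma)$ is $p$-independent in $D$, so $\bar a$ is $p$-independent in $D_1$. Thus $D_1/K$ is separable \cite[\S5.1]{ILS}, and there is a $K$-embedding $\sigma:D_1\to\U$. By Lemma~\ref{unfold}, the definable function $\d(f^{1/p})$ takes the value $\sigma(u_1)$ at $\sigma(x)\in X$. This contradicts Lemma~\ref{transc}.

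\smallskip
\noindent\underline{Infinite $\epsilon$.} Embed $D$ over $K$ with closed image. Then $f(X)$ contains a constant $\gamma_0\notin\U^pC_K$. Any constant outside $\U^pC_K$ is transcendental over $K$ and generates a closed field over $K$. So all such constants have the same type over $K$, and all of them lie in $f(X)$. Take $u$ differentially transcendental over a model containing $K$ and $\gamma_0$. Then $\gamma_0+u^p\in f(X)$, so $(f-\gamma_0)^{1/p}$ takes the value $u$. This again contradicts Lemma~\ref{transc}.

\smallskip
For general $L$, Lemma~\ref{amalg} gives a model $K\supseteq L$ that is algebraically independent from $D$ over $L$. Then $D/L$ is separable and of finite transcendence degree, so as before $D=L(z)$ for a tuple $z$. We have
$$\rho(z/L)\ge\rho(z/K)=\td(z/K)=\td(z/L),$$
and Lemma~\ref{rho} applies.
\end{proof}

\begin{lemma}\label{rank}
Let $Y\subseteq s^\sharp$, with $Y$ and $s$ defined over a model $K_0$. Suppose $\rho(z/K)=\td(z/K)$ for all $z\in Y$ and all models $K\supseteq K_0$. Then $Y$ has finite Morley rank.
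\end{lemma}
\begin{proof}
By Lemma~\ref{rho} and Fact~\ref{basic}, the type of $z\in Y$ over $K$ is determined by its locus. We show by induction that $\RM(Y\cap Z)\le\dim Z$ for every irreducible variety $Z$. Of two disjoint definable subsets of $Y\cap Z$, at least one contains no generic point of $Z$. By compactness that one lies in a proper closed subset of $Z$, and so it has rank less than $\dim Z$.
\end{proof}

\begin{theorem}\label{dich}
A definable set $X$ is narrow if and only if it has ordinal Morley rank, and if and only if it has finite Morley rank. Suppose $X$ is narrow and defined over a model $K$, and let $x\in X$. Then some $K$-definable subset of $X$ containing $x$ is in $K$-definable bijection with a set $V^\sharp$, in such a way that $x$ goes to a generic point.
\end{theorem}
\begin{proof}
The chain of definable subgroups $\U\supsetneq\U^p\supsetneq\cdots$ shows that $\U$ does not have ordinal Morley rank. Hence neither does a wide set.

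Let $X$ be narrow. Write $K\langle h(x)\rangle=K(z)$, with $z$ generic in a $D$-variety $V$. Then $z$ and $x$ are interdefinable over $K$, and $V$ has no first integral. By Lemma~\ref{generic} and compactness, we obtain the required bijection after removing a hypersurface from $V$. Now $V^\sharp$ is narrow and quantifier-free $\Ld$-definable. By Proposition~\ref{tame} and Lemma~\ref{rank} it has finite Morley rank. Finitely many such pieces cover $X$.
\end{proof}

A product of sets of ordinal Morley rank has ordinal Morley rank. So products of narrow sets are narrow.

\begin{corollary}\label{fork}
Let $Y\subseteq s^\sharp$ be narrow and quantifier-free $\Ld$-definable, with $Y$ and $s$ defined over a closed field $L$. Let $z\in Y^r$.
\begin{enumerate}
\item The field $L(z)$ is closed, and $\rho(z/L)=\td(z/L)$.
\item For closed $L'\supseteq L$, the type $\tp(z/L')$ forks over $L$ if and only if $\td(z/L')<\td(z/L)$.
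\end{enumerate}
\end{corollary}
\begin{proof}
Part (1) is Proposition~\ref{tame} for $Y^r$. For (2), transitivity allows us to assume that $L'$ is a model. Let $W$ be the locus of $z$ over $L'$. By Lemma~\ref{generic}, the generic points of $W^\sharp$ determine a global type, which an automorphism fixes exactly when it fixes the $D$-variety $W$. So this is the nonforking extension of $\tp(z/L')$, and over $L$ its canonical base is the field of definition of $W$. That field lies in $\acl(L)=L^{\sep}$ exactly when $\td(z/L')=\td(z/L)$.
\end{proof}

\section{A uniform bound on $p$-rank}\label{secbound}

The goal of this section is Proposition~\ref{key}. It applies to every system $\d z=s(z)$, narrow or not. We first deal with coefficients that may be differentially transcendental.

\begin{definition}
Let $C\subseteq E\subseteq M\subseteq\U$ be fields, with $E/C$ finite and $M$ differential. The pair $(E,M)$ is \emph{good} if $\rho(z/E)=\rho(z/M)$ for every tuple $z$ such that the entries of $\d z$ lie in $E(z)$.
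\end{definition}

We abbreviate this condition on $z$ to $\d z\in E(z)$. If $(E,M)$ is good and $\d w\in E(w)$, then $(E(w),M(w))$ is good, by additivity.

\begin{lemma}\label{good}
Let $a$ be a tuple, $E_j=C(a,\d a,\dots,\d^ja)$ and $M=\bigcup_jE_j$. Then $(E_k,M)$ is good for all large $k$.
\end{lemma}
\begin{proof}
Suppose $\d z\in E_k(z)$, and put $d_j(z)=\rho(\d^{j+1}a/E_j(z))$ for $j\ge k$. This sequence is nonincreasing. Indeed, $\d$ maps $E_j(z)$ into $E_{j+1}(z)$. So if some entries of $\d^{j+1}a$ generate $E_{j+1}(z)$ over $E_j(z)$, their derivatives generate $E_{j+2}(z)$ over $E_{j+1}(z)$.

Taking $z$ empty, choose $k$ so large that $d_j(\emptyset)$ has a constant value $d$ for $j\ge k$. For general $z$ we have $d_j(z)\le d$, and additivity gives
$$\rho(z/E_k)-\rho(z/E_J)=\sum_{j=k}^{J-1}\bigl(d-d_j(z)\bigr).$$
The left side is bounded as $J$ grows. The summands are nonnegative and nondecreasing, so they all vanish.
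\end{proof}

\begin{lemma}\label{JH}
Let $(E,M)$ be good and $m\ge1$. There is a number $\beta$, computable from $p$, $m$ and $[E:C]$, with the following property. For every finite extension $E'\subseteq\U$ of $E$, the set
$$\mathcal T=\{\Phi\in(E')^m:\d\Phi\in E(\Phi)\}$$
is a finite union of subsets, each of which generates an extension of $E$ of degree at most $p^\beta$.
\end{lemma}
\begin{proof}
The field $M(\mathcal T)$ is differential and finite over $M$. So it is a differential module over $M$, and each $M(\Phi)$, $\Phi\in\mathcal T$, is a submodule of dimension at most $\mu=p^m$. Partition $\mathcal T$ according to the set of isomorphism types of composition factors of $M(\Phi)$. By the Jordan--H\"older theorem there are finitely many classes. Fix a class and an element $\Phi_0$ of it.

Choose a column $e$ of monomials in $\Phi_0$ that is a basis of $E(\Phi_0)$ over $E$. By goodness it is also a basis of $M(\Phi_0)$ over $M$, and $\d e=Ae$ for a matrix $A$ over $E$. Choose an invertible matrix $\Psi$ over $\U$ with $\d\Psi=A\Psi$. Put $E_1=E(\Psi)$ and $M_1=M(\Psi)$. The pair $(E_1,M_1)$ is good, and $[E_1:E]\le p^{\mu^2}$.

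The module $M_1\otimes_MM(\Phi_0)$ is trivial, with horizontal basis $\Psi^{-1}e$. So every composition factor of $M(\Phi_0)$ becomes trivial over $M_1$. Now let $\Phi$ be any element of the class. Then $M_1\otimes_MM(\Phi)$ is unipotent, and so is its quotient $N=M_1(\Phi)$. Put $Z=E_1(\Phi)$. By goodness, an $E_1$-basis of $Z$ is an $M_1$-basis of $N$.

We construct an $E_1$-basis $z_1,z_2,\dots$ of $Z$ with
\begin{equation}\label{tri}
\d z_j\in\sum_{i<j}E_1z_i.
\end{equation}
Suppose $z_1,\dots,z_{j-1}$ have been found and do not span $Z$. They span a submodule $N'$ of $N$. Complete them to a basis of $Z$ by monomials $e_1,\dots,e_t$ in $\Phi$. Each $\d e_l$ lies in $Z$, so the matrix $B$ of $\d$ on $N/N'$ in this basis has entries in $E_1$. Since $N/N'$ is unipotent, there is a nonzero row $b$ over $M_1$ with $\d b=-bB$. Goodness gives $\rho(b/E_1)=\rho(b/M_1)=0$. So the entries of $b$, and then those of $\d b$, lie in $E_1$. Put $z_j=\sum_lb_le_l$. Then $\d z_j\in Z\cap N'$, which is \eqref{tri}.

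For a finite extension $G\subseteq \U$ of $C$, let $I(G)$ be the field generated over $G$ by $\{u\in\U:\d u\in G\}$. Modulo $C$, this set is a $C$-vector space of dimension at most $[G:C]$. Hence $[I(G):G]\le p^{[G:C]}$. By \eqref{tri}, $z_j$ lies in the $j$-th iterate $I^j(E_1)$, and so $Z\subseteq I^\mu(E_1)$. This field does not depend on $\Phi$, and its degree over $E$ has a bound of the required kind.
\end{proof}

Let $a$ be a tuple such that the coefficients of $s$ lie in $\mathbb F_p\langle a\rangle$. We call $c=(a,\d a,\dots,\d^ka)$ a \emph{control tuple} for $s$ if $C(c)$ contains these coefficients and $(C(c),C\langle a\rangle)$ is good. By Lemma~\ref{good}, this holds for all large $k$.

\begin{proposition}\label{key}
Let $s$ be an $m$-tuple of polynomials, with control tuple $c$. There is a number $\beta$, computable from $p$, $m$ and $[C(c):C]$, with the following property. For every model $K$ containing $c$, every $K$-indiscernible sequence $(z_i)$ in $s^\sharp$, and every $r$,
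$$\rho(z_1\dots z_r/c)\le r\,\rho(z_1/K)+\beta.$$
\end{proposition}
\begin{proof}
Put $E=C(c)$, $z=z_1$ and $e=\rho(z/K)$. Choose a subtuple $w$ of $z$, of length $e$, that generates $CK(z)$ over $CK$. The monomials $w^\alpha$, $\alpha\in\{0,\dots,p-1\}^e$, are a basis. So each entry $y$ of $z$ can be written as
$$y=\sum_\alpha\Phi_{y,\alpha}w^\alpha,\qquad\Phi_{y,\alpha}\in CK.$$
The tuple $\Phi$ of all these coefficients has length at most $mp^m$. Differentiating gives
$$\sum_\alpha(\d\Phi_{y,\alpha})w^\alpha=\d y-\sum_\alpha\Phi_{y,\alpha}\d(w^\alpha).$$
As $\d z=s(z)$, the right side lies in $E(\Phi,w)=\bigoplus_\alpha E(\Phi)w^\alpha$. Comparing coefficients over $CK$, we get $\d\Phi\in E(\Phi)$.

Choose a tuple $b$ from $K$ such that the entries of $\Phi$ lie in $E'=E(b)$. An automorphism over $K$ sending $z$ to $z_i$ preserves $E$ and $E'$. It sends $(w,\Phi)$ to a pair $(w_i,\Phi_i)$, where $\Phi_i$ has entries in $E'$, $\d\Phi_i\in E(\Phi_i)$, and $z_i$ has entries in $E(\Phi_i,w_i)$. By Lemma~\ref{JH}, infinitely many of the $\Phi_i$ lie in one extension of $E$ of degree at most $p^\beta$. Any $r$ of the corresponding $z_i$ satisfy the inequality. Indiscernibility finishes the proof.
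\end{proof}

\section{Sets of finite Morley rank}\label{secfinite}

In this section we complete the proof of Theorem B. We use the following compactness argument twice.

\begin{lemma}\label{fibres}
Let $S\subseteq(\U^m)^r$ be definable over a model $K$, and suppose $\td(z/K)<r(e+1)$ for all $z\in S$. Then there are finitely many $K$-constructible sets $T\subseteq(\mathbb A^m)^{j}$, with $1\le j\le r$, such that:
\begin{itemize}
\item every fibre $T(b)\subseteq\mathbb A^m$, for $b\in(\mathbb A^m)^{j-1}$, has dimension at most $e$;
\item each $z\in S$ satisfies $z_j\in T(z_1,\dots,z_{j-1})$ for one of these sets.
\end{itemize}
\end{lemma}
\begin{proof}
For each $z\in S$ there is a $j$ with $\td(z_j/K(z_1,\dots,z_{j-1}))\le e$. This is witnessed by such a set $T$. Now apply compactness.
\end{proof}

\begin{theorem}\label{degree}
Let $V$ be a $D$-variety with $V^\sharp$ narrow. Then the $D$-subvarieties of $V$, over all models, have bounded degree.
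\end{theorem}
\begin{proof}
Let $V$ be defined over a model $K_0$ that contains a control tuple $c$. Let $\beta$ be as in Proposition~\ref{key}, and put $r=\beta+1$. Fix $e\le\dim V$, and let
$$S=\{z\in(V^\sharp)^r:\rho(z/c)\le re+\beta\}.$$
For $z\in S$, Corollary~\ref{fork} gives $\td(z/K_0)=\rho(z/K_0)<r(e+1)$. So Lemma~\ref{fibres} applies to $S$.

Let $W$ be a $D$-subvariety of dimension $e$ over a model $K\supseteq K_0$. Take a free sequence $(z_i)$ of generic points of $W^\sharp$ over $K$. By Proposition~\ref{key}, $(z_1,\dots,z_r)\in S$. So $z_j\in T(z_1,\dots,z_{j-1})$ for one of the finitely many sets $T$. The point $z_j$ is generic in $W$ over $K(z_1,\dots,z_{j-1})$, and the fibre has dimension at most $e$. Hence $W$ is an irreducible component of the closure of this fibre. By B\'ezout's theorem, such components have bounded degree.
\end{proof}

Let $F$ be a closed field that is differentially generated by a tuple $a$. A \emph{cell} over $F$ is a nonempty set
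$$\{z\in W(\U)\cap s^\sharp:\rho(z/c)=\dim W\}.$$
Here $W$ is an $F$-irreducible variety, $s$ is over $F$, and $c=(a,\dots,\d^ka)$ is a control tuple for $s$. A point $z$ of the cell satisfies
$$\dim W=\rho(z/c)=\rho(z/F)\le\td(z/F)\le\dim W.$$
So $z$ is generic in $W$, and $F(z)$ has no new constants. By Fact~\ref{basic}, a cell is the set of realisations of one complete type over $F$. This type is determined by quantifier-free $\Ld$-formulas, so by compactness the cell is quantifier-free $\Ld$-definable.

\begin{theorem}\label{cat}
Let $X$ be narrow and definable over such a field $F$. Then each $X^r$ is a finite disjoint union of sets in $F$-definable bijection with cells. In particular, $X^r$ realises only finitely many types over $F$.
\end{theorem}
\begin{proof}
As $X^r$ is narrow, we may assume $r=1$. Let $x\in X$. By Proposition~\ref{tame}, $F\langle h(x)\rangle=F(z)$, where $\d z=s(z)$ for some $s$ over $F$, and $\rho(z/F)=\td(z/F)$. By goodness, $z$ lies in a cell. Since $x$ and $z$ are interdefinable over $F$, the type $\tp(x/F)$ is isolated. Compactness gives the result.
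\end{proof}

\begin{proof}[Proof of Theorem B]
Theorem~\ref{dich} shows that (i), (ii) and (iii) are equivalent. If (iv) holds, stability shows that $X$ has only countably many types over each countable model. This gives (ii).

Conversely, let $X$ be narrow. Finitely many formulas can be coded by one, so by Theorem~\ref{dich} we may assume $X=V^\sharp$. Let $N$ be the bound of Theorem~\ref{degree}. A variety of degree at most $N$ is the zero set of polynomials of degree at most $N$. So the locus of a point of $X$ over a model $K$ is determined by the polynomials over $K$ of degree at most $N$ that vanish at it. The locus determines the type, and (iv) follows by compactness.

The last assertion follows from Theorem~\ref{cat} and the Ryll-Nardzewski theorem.
\end{proof}

\begin{remark}
The hypothesis on $F$ cannot be replaced by finite generation in $\Ll$. Let $\d t=1$, and let $x_0,x_1,\dots$ be distinct nonzero solutions of $\d x=x^{p+1}$. By compactness there are elements $u_j$ with $u_j=x_j^p+tu_{j+1}^p$ for all $j$. Then $\d u_j=u_{j+1}^p$, and so every $x_j$ lies in the substructure generated by $t$ and $u_0$. Theorem~\ref{cat} therefore does not settle the case of arbitrary parameters in Theorem A. For that we use Proposition~\ref{key}.
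\end{remark}

\section{Strongly minimal sets}\label{secsm}

In this section we prove Theorem A. We begin by excluding groups.

\begin{proposition}\label{nogroup}
No infinite definable group has finite Morley rank.
\end{proposition}
\begin{proof}
Suppose otherwise. By Reineke's theorem there is an infinite connected commutative definable group $H$ of finite Morley rank, defined over a model $K$. By Theorem~\ref{dich}, a generic $a\in H$ is interdefinable over $K$ with a generic point $z_a$ of a narrow set $V^\sharp$.

For independent generics $a,b\in H$, Corollary~\ref{fork} and Lemma~\ref{amalg} show that $z_a$ and $z_b$ are algebraically independent over $K$, and that
$$\dcl(Kab)=K(z_a,z_b)=K(z_a,z_{a+b})=K(z_b,z_{a+b}).$$
By Weil's theorem \cite{We}, $V$ is birational over $K$ to a connected commutative algebraic group $G$ in which $z_{a+b}=z_a+z_b$. As usual, $a\mapsto z_a$ extends to an injective definable homomorphism $H\to G(\U)$.

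Let $q\ne p$ be a prime. Multiplication by $q^j$ on $G$ is an \'etale isogeny. So $q^ja$ is interalgebraic with $a$, and is generic in $H$. The locus of $(z_a,z_{q^ja})$ is a $D$-subvariety of $V\times V$, and its second projection has degree $|G[q]|^j$. By Theorem~\ref{degree}, $G[q]=0$. Hence $G$ is unipotent.

The group $G/pG$ is nontrivial, smooth and killed by $p$. It therefore embeds in a vector group \cite[Appendix B.1]{CGP}. The map $G\to G/pG$ is smooth, so there is a homomorphism $G\to\mathbb G_a$ with nonzero differential.

Identify $L=K(z_a)$ with $K(G)$, and let $A\subseteq L$ be the $K$-vector space of homomorphisms $G\to\mathbb G_a$. If $f\in A$, then $\d f$ is a rational function $f_1$ with $f_1(z_a+z_b)=f_1(z_a)+f_1(z_b)$. So $\d A\subseteq A$. The subspace $A_0=A\cap KL^p$ is also stable under $\d$. It is the kernel of the map $f\mapsto df$ into the space of invariant forms on $G$. So $A/A_0$ is a nonzero finite-dimensional differential module over $K$, and it has a nonzero horizontal vector.

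We thus have $f\in L\setminus KL^p$ with $\d f=\sum_ik_il_i^p$, where $k_i\in K$ and $l_i\in L$. Choose $k_i'\in K$ with $\d k_i'=k_i$. Then $f-\sum_ik_i'l_i^p$ is a constant outside $KL^p$. This contradicts Proposition~\ref{tame}.
\end{proof}

We use two results of Hrushovski; see \cite[Chapter 5, \S\S1 and 3]{Pi}.

\begin{fact}\label{gst}
Let $X$ be a strongly minimal structure.
\begin{enumerate}
\item If the canonical bases of the stationary types of rank one in $X^2$ have bounded rank, then $X$ is locally modular.
\item If $X$ is locally modular and not geometrically trivial, then it interprets an infinite group.
\end{enumerate}
\end{fact}

\begin{proof}[Proof of Theorem A]
Finitely many points can be put into classes of their own. So by Theorem~\ref{dich} we may assume $X=V^\sharp$, where $V$ has dimension $n\ge1$. Let $V$ be defined over a model $K_0$ that contains a control tuple $c$. By Corollary~\ref{fork} and Lemma~\ref{amalg}, for every tuple $z$ of points of $X$ and every model $K\supseteq K_0$,
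$$\rho(z/K)=\td(z/K)=n\cdot\RM(z/K).$$
Let $\beta$ be given by Proposition~\ref{key} for $V\times V$. Choose $r>\beta/n$, and put
$$S=\{z\in X^{2r}:\rho(z/c)\le rn+\beta\}.$$
The set $S$ is $K_0$-definable and has two properties.
\begin{itemize}
\item[(a)] It contains no tuple of $2r$ independent generic points over $K_0$.
\item[(b)] It contains the first $r$ terms of every Morley sequence in a type of rank one in $X^2$ over a model $K\supseteq K_0$.
\end{itemize}

\smallskip
\noindent\underline{Triviality.} Let $(z_i)$ be a Morley sequence as in (b). By (a), there is a $j\le r$ with $\RM(z_j/K_0z_1\dots z_{j-1})\le1$. So the canonical base of the type is algebraic over $K_0z_1\dots z_{j-1}$, and has rank less than $2r$ over $K_0$. By Fact~\ref{gst}(1), $X$ is locally modular.

The structure induced on $X$ over $K_0$ has infinitely many constants, so it weakly eliminates imaginaries. Finite sets of tuples are coded in any field. Hence a group interpretable in $X$ is definably isomorphic to a definable group in $\U$ of finite Morley rank. By Proposition~\ref{nogroup} and Fact~\ref{gst}(2), $X$ is geometrically trivial.

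\smallskip
\noindent\underline{Finiteness.} By (a) and triviality, each tuple in $S$ has an entry in $K_0$, or has two entries that are interalgebraic over $K_0$. By compactness there is one symmetric $K_0$-definable relation $\Gamma\subseteq X^2$, with finite fibres, such that each tuple in $S$ has an entry in $K_0$ or two entries related by $\Gamma$.

Let $y,y'\in X$ be generic and interalgebraic over $K_0$. Take a Morley sequence $(y_i,y_i')$ in $\tp(y,y'/K_0)$. Its first $r$ terms form a tuple in $S$. No entry lies in $K_0$, and entries with different indices are independent. So $(y_i,y_i')\in\Gamma$ for some $i$, and hence $(y,y')\in\Gamma$.

Thus $\Gamma$ is the relation of interalgebraicity on generic points. By compactness, after changing it at finitely many points, it is an equivalence relation on $X$ with finite classes. Let $K\supseteq K_0$ be a model. By triviality and stable embeddedness, pairwise inequivalent points of $X$ outside $K$ are independent over $K$. So the type over $K$ of a tuple from $X/\Gamma$ is determined by the equalities among its entries and with classes from $K$. Hence $X/\Gamma$ is pure.
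\end{proof}

For autonomous equations of order one the dichotomy is explicit. Let $k$ be a small subfield of $C$, and let $f\in k(x)$ be nonzero. The derivation $\partial=f\,d/dx$ of $k(x)$ satisfies $\partial^p=g\partial$ for some $g\in k(x)$. We have $\partial g=0$, because $\partial$ commutes with $\partial^p$.

\begin{proposition}
The set $X$ defined by $\d x=f(x)$ is strongly minimal if $g\notin k$, and wide if $g\in k$.
\end{proposition}
\begin{proof}
Let $K\supseteq k$ be a model and $x\in X\setminus K$. Then $x$ is transcendental over $K$, and
$$\d^{p^j}x=g(x)^{1+p+\dots+p^{j-1}}f(x).$$
If $g\notin k$, these elements are linearly independent over $K$. Given a tuple $b$ from $K$, some nontrivial $K$-linear combination of the derivations $\d^{p^j}$ kills $b$. It then kills $C(b)$, but it does not kill $x$. So $\rho(x/K)=1$. By Lemma~\ref{generic}, $X$ has exactly one nonalgebraic type over each such $K$.

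If $g\in k$, the derivation $\d^p-g\d$ kills all generic solutions, and its kernel has dimension at most $p$ over $C$. So two algebraically independent solutions have $p$-rank at most $1$ over $K$. By Corollary~\ref{fork}, $X$ is wide.
\end{proof}

For $f=x^{p^e+1}$ with $e>0$ we have $g=x^{(p-1)p^e}$. This recovers the strong minimality of the examples in \cite{KLM}.

\section{First integrals and strongly minimal quotients}\label{secquot}

In this section we prove Theorem C. The $D$-varieties here are not assumed to be narrow.

\begin{lemma}\label{minimal}
Let $V$ be a $D$-variety over $K$, of dimension $n\ge1$, with no first integral. Suppose that no generic point $z$ of $V^\sharp$ over $K$ satisfies $0<\td(z/K')<n$ for a model $K'\supseteq K$. Then $V^\sharp$ becomes strongly minimal after a hypersurface over $K$ is removed.
\end{lemma}
\begin{proof}
Take a control tuple $c$ in $K$, and $\beta$ as in Proposition~\ref{key}. Put $r=\beta+1$ and
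$$S=\{z\in(V^\sharp)^r:\rho(z/c)<rn\}.$$
By Lemma~\ref{generic}, every $z\in S$ has $\td(z/K)<rn$. Apply Lemma~\ref{fibres} with $e=n-1$. Let $\Sigma$ be the set of $y\in V^\sharp$ such that, for one of the resulting sets $T$ and some $b$ in $\U$, we have $y\in T(b)$ and $y\notin\acl(Kb)$. This set is type-definable over $K$.

If $y\in\Sigma$, some model $K'\supseteq Kb$ does not contain $y$, and then $0<\td(y/K')<n$. So $\Sigma$ contains no generic point of $V$ over $K$. By compactness, some polynomial $g\notin I(V)$ over $K$ vanishes on $\Sigma$.

Now suppose $y\in V^\sharp$ and $0<\td(y/K')<n$ for a model $K'\supseteq K$. Take a free sequence $(y_i)$ in $\tp(y/K')$. By Proposition~\ref{key}, $(y_1,\dots,y_r)\in S$. So $y_j\in T(y_1,\dots,y_{j-1})$ for some $T$. The sequence is indiscernible and nonconstant, so $y_j\notin\acl(Ky_1\dots y_{j-1})$. Hence $y_j\in\Sigma$, and $g(y)=0$.

Thus a point of $V^\sharp$ with $g\ne0$ either lies in $K'$ or is generic over $K'$. Lemma~\ref{generic} finishes the proof.
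\end{proof}

The choice of $b$ below adapts the usual proof that a type of finite rank is nonorthogonal to a minimal type \cite[Chapter 2, \S5]{Pi}.

\begin{proof}[Proof of Theorem C]
Write $L=K(V)$, for a $D$-variety $V$ of dimension $n\ge1$, and assume that $V$ has no first integral. We use induction on $n$. If Lemma~\ref{minimal} applies, we are done. Otherwise, let $d$ be maximal with $0<d<n$ such that some generic point $z$ of $V^\sharp$ over $K$ has transcendence degree $d$ over some model $K_1\supseteq K$. Let $W$ be the locus of $z$ over $K_1$.

The field of definition of $W$ over $K$ is a differential field. To see this, apply the derivation to a reduced Gr\"obner basis of $I(W)$ and reduce modulo that basis. So this field is $K(b)$, with $b$ generic in a $D$-variety $Z$ over $K$. We have $\dim Z>0$, since $W\ne V$.

Choose a generic point $b^*$ of $Z^\sharp$ over $K$ and a model $K_2\supseteq K$ with $\td(b^*/K_2)$ positive and as small as possible. Transport $W$ along the differential isomorphism $K(b)\to K(b^*)$. Then choose a generic point $z^*$ of the resulting $D$-variety over a model containing $K_2(b^*)$. The pairs $(z,b)$ and $(z^*,b^*)$ have the same locus over $K$, and we drop the stars.

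If $\td(z/K_2)=d$, then $W$ is defined over $K_2$, so $b$ lies in $K_2$, which is false. By the maximality of $d$,
\begin{equation}\label{drop}
\td(z/K_2)=n,\qquad\td(z/K_2(b))=d.
\end{equation}
Moreover $K_2(z,b)/K_2(b)$ is separable, because $W$ is geometrically integral.

Let $Z_2$ be the locus of $b$ over $K_2$. We claim that it has no first integral. Suppose $\gamma$ is one. Then $K_2(b)/K_2(\gamma)$ is separable. So the locus of $b$ over $K_2(\gamma)^{\sep}$ is geometrically integral, and is a $D$-variety of dimension $\dim Z_2-1$ over any model containing $K_2(\gamma)$. Its generic points are generic in $Z$ over $K$. By minimality, $\dim Z_2=1$. Hence $\rho(b/K_2)=0$, and
$$\rho(z/K_2)=\rho(z/K_2(b))\le d<n.$$
This contradicts Lemma~\ref{generic}, and proves the claim.

By minimality again, Lemma~\ref{minimal} applies to $Z_2$. So $b$ is generic in a strongly minimal set over $K_2$. By \eqref{drop}, $b$ is not generic in $Z_2$ over any model containing $K_2(z)$. Hence $b$ lies in $\acl(K_2z)=K_2(z)^{\sep}$, and $\dim Z_2=n-d$.

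The locus of $(z,b)$ over $K_2$ is therefore a $D$-variety $V'$ with two dominant projections that respect the derivations. One is generically \'etale onto $V$. The other is separable, onto a $D$-variety of dimension $n-d$. These are first-order conditions on the coefficients of the defining equations. Since $K\prec K_2$, such a $V'$ exists over $K$.

We obtain a tuple $b'$ in $L^{\sep}$ such that $K(b')$ is a differential field of transcendence degree $n-d$ over $K$, and $L(b')/K(b')$ is separable. By additivity and Lemma~\ref{rho}, $\rho(b'/K)\ge n-d$. So $K(b')$ has no new constants, and the induction hypothesis applies to it.
\end{proof}

\section{Computing Morley rank}\label{secalg}

In this last section we prove Theorem D. We use the theorem of Cherlin, Harrington and Lachlan that an $\aleph_0$-categorical $\aleph_0$-stable structure is one-based, and the fact that Morley rank and Lascar rank agree in such a structure; see \cite{CHL} and \cite[Chapter 2, \S5]{Pi}.

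\begin{proof}[Proof of Theorem D]
Let $c$ generate $F$ as a field. Then $C(c)$ is a differential field, so $c$ is a control tuple for every $s$ over $F$. The theory of $(\U,c)$ is axiomatised by $\SDCFe$, the differential field diagram of $F$, and the statement that a fixed differential $p$-basis of $F$ is $p$-independent. It is complete by quantifier elimination, and hence decidable. For a variety over $F$ we can decide irreducibility, and compute the dimension and the number of geometric components. In particular we can enumerate the cells over $F$.

Given $X$, we run two searches in parallel.
\begin{enumerate}
\item Search for a formula that, for some value of its parameters, defines a map from $X$ onto $\U$.
\item Search for an $F$-definable bijection between $X$ and a finite disjoint union of cells $Y$, together with a partition of each $Y^{\beta+1}$ into finitely many cells. Here $\beta$ is the number of Proposition~\ref{key} for $Y$.
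\end{enumerate}
If $X$ is wide, the first search stops. If $X$ is narrow, the second stops, by Theorem~\ref{cat} and Corollary~\ref{fork}(1).

Conversely, suppose the second search stops. Let $Y$ be one of the cells, $r=\beta+1$, and $K\supseteq F$ a model. For $z\in Y$ and a free sequence $(z_i)$ in $\tp(z/K)$, we have
$$r\td(z/K)\le\td(z_1\dots z_r/F)=\rho(z_1\dots z_r/c)\le r\rho(z/K)+\beta.$$
So $\td(z/K)=\rho(z/K)$, and $X$ is narrow by Lemma~\ref{rank}. Thus exactly one search stops, and we can decide whether $X$ has finite Morley rank.

It remains to compute the rank and degree of a narrow cell $Y$. Its degree is the number of geometric components of its locus. For each $r$ we can find the partition of $Y^r$ into cells. This lists the types over $F$ in $Y^r$, with their transcendence degrees, and we can compute their restrictions to subtuples. By Corollary~\ref{fork}(2), we can then decide forking between tuples from $Y$.

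The structure induced on $Y$ is $\aleph_0$-categorical and $\aleph_0$-stable. Let $A\subseteq Y$ be finite, and let $y\in Y$ be nonalgebraic over $FA$. We claim that
$$\RM(y/FA)=1+\max\{\RM(y/FAy'):y'\in Y\text{ and }\tp(y/FAy')\text{ forks over }FA\}.$$
Indeed, $\tp(y/FA)$ has a stationary extension of rank exactly one less. Let $y,y'$ be independent realisations of it. By one-basedness its canonical base is algebraic over $FAy'$. So $\tp(y/FAy')$ has that same rank, which proves the claim.

The maximum ranges over finitely many known types, and the transcendence degree of $y$ drops at each step. So the recursion terminates and computes $\RM(Y)$.
\end{proof}

\end{document}
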